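# A pointwise Blaschke–Santaló inequality and Faifman's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Blaschke–Santaló inequality compares the volume of $K\times K^\circ$ with that of $B\times B$, where $B$ is the Euclidean ball. We prove that for symmetric $K$ the comparison holds separately on every level set of $\langle x,y\rangle$. Thus ellipsoids maximize $\int_K\int_{K^\circ}\phi(\langle x,y\rangle)$ for every $\phi\ge0$. They also maximize the norm of every integral operator with kernel $\phi(\langle x,y\rangle)$ between $K$ and $K^\circ$. Without any symmetry, we prove a sharp $L^p$ bound for the kernel $e^{\langle x,y\rangle-V(x)-V^*(y)}$. This bound derives the Blaschke–Santaló inequality from Beckner's Hausdorff–Young inequality, and it proves Faifman's conjecture on the volume of balls in Funk geometry.

## 1. Introduction

Throughout, $n\ge2$ and $B$ is the Euclidean unit ball of $\mathbb R^n$. Convex bodies contain the origin in their interior, and "symmetric" means $K=-K$. Put
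$$v(K)=\frac{|K|\,|K^\circ|}{|B|^2}.$$
The Blaschke–Santaló inequality says that $v(K)\le1$ if the centroid of $K$ is the origin, with equality exactly for ellipsoids (see [MP]).

### Previous results

Nakamura and Tsuji [NT1, NT2] obtain inequalities of this type from inverse Brascamp–Lieb inequalities. For two functions, their functional can be written as
$$\iint e^{\frac{r}{1-r^2}\langle x,y\rangle}\big(f(x)g(y)\big)^{\frac1{1-r^2}}\,dx\,dy,\qquad 0<r<1. \tag{1}$$
They prove a sharp lower bound for even $f,g$. They then let $r\to1$, where the duality relation $f(x)g(y)\le e^{-\langle x,y\rangle}$ supplies a crude upper bound. For convex bodies, the analogous lower bounds are due to Lutwak and Zhang [LZ].

Since [NT2], evenness has been removed from its Gaussian saturation theorem [CW], the full Kolesnikov–Werner conjecture has been proved [MB], and so has Cordero-Erausquin's weighted Santaló conjecture [WS]. These results all bound a product of separate integrals.

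A finer question is how $\langle x,y\rangle$ is distributed on $K\times K^\circ$. It calls for sharp *upper* bounds on functionals such as (1). To our knowledge, the best previous results are the following.

* Ball [Ba] conjectured in 1986 that ellipsoids maximize $\int_K\int_{K^\circ}\langle x,y\rangle^2$ among symmetric bodies, and he proved this for unconditional bodies. Huang and Li [HL] gave a functional version. Böröczky, Patsalos and Saroglou [BPS] proved the conjecture in 2026.

* Faifman [Fa] proved the corresponding inequality for $\langle x,y\rangle^{2j}$, $j\in\mathbb N$, for unconditional bodies and functions. He also considered
$$\mathcal V_K(a)=\int_{aK}|(K-x)^\circ|\,dx,\qquad 0<a<1.$$
This is $|B|$ times the Holmes–Thompson volume of the ball of radius $-\log(1-a)$ about the origin in the Funk geometry of $K$. He proved $\mathcal V_K(a)\le\mathcal V_B(a)$ for unconditional $K$, and conjectured it for every $K$ with centroid at the origin. The limit $a\to0$ is the Blaschke–Santaló inequality, and the limit $a\to1$ is the centro-affine isoperimetric inequality.

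### New results

**Theorem A (pointwise inequality).** *Let $K\subset\mathbb R^n$ be a symmetric convex body. For every Borel function $\phi:[-1,1]\to[0,\infty]$,*
$$\int_K\int_{K^\circ}\phi(\langle x,y\rangle)\,dy\,dx\ \le\ \sqrt{v(K)}\,\int_B\int_B\phi(\langle x,y\rangle)\,dy\,dx. \tag{2}$$

The choice $\phi=1$ gives $v\le\sqrt v$. This is the Blaschke–Santaló inequality, which the proof does not use. Hence ellipsoids maximize the left side of (2) for every $\phi\ge0$. By the classical equality case, they are the only maximizers whenever the integral over $B\times B$ is positive and finite.

The image of Lebesgue measure on $K\times K^\circ$ under $\langle x,y\rangle$ has the even density
$$m_K(t)=\int_K\frac{\operatorname{vol}_{n-1}\{y\in K^\circ:\langle x,y\rangle=t\}}{|x|}\,dx,$$
which is continuous by dominated convergence. Theorem A therefore says that
$$m_K(t)\le\sqrt{v(K)}\;m_B(t)\le m_B(t)\qquad\text{for every }t. \tag{3}$$

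For a regular hexagon the first inequality is an equality at $t=0$, so the exponent $1/2$ cannot be increased in general. Symmetry is necessary for comparing all even moments. If $K\ne-K$, then $\langle x,y\rangle<-1$ on an open subset of $K\times K^\circ$, and the even moments tend to infinity.

**Corollary 1 (all moments, for functions).** *Let $f,g:\mathbb R^n\to[0,\infty)$ be even Borel functions and let $\psi:(0,\infty)\to[0,\infty)$ be Borel. Suppose that $f(x)g(y)\le\psi(\langle x,y\rangle)^2$ whenever $\langle x,y\rangle>0$. Then for every real $p>-1$,*
$$\iint|\langle x,y\rangle|^pf(x)g(y)\,dx\,dy\le\iint|\langle x,y\rangle|^p\,\psi(|x|^2)\,\psi(|y|^2)\,dx\,dy.$$

For a bounded Borel function $\phi:[-1,1]\to\mathbb C$, define
$$T^K_\phi:L^2(K)\to L^2(K^\circ),\qquad T^K_\phi f(y)=\int_K\phi(\langle x,y\rangle)f(x)\,dx.$$
Theorem A compares the Hilbert–Schmidt norms of these operators. Their operator norms can be compared too.

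**Theorem B (operator inequality).** *For every symmetric convex body $K$ and every such $\phi$,*
$$\|T_\phi^K\|\le\|T_\phi^B\|.$$

The case $\phi=1$ is again Blaschke–Santaló, and $\phi(t)=t$ is the main inequality of [BPS]. The case $\phi(t)=e^{-2\pi ict}$, $c>0$, is a sharp uncertainty principle. If $f$ is supported in $K$, then
$$\int_{cK^\circ}|\widehat f|^2\le\Lambda_n(c)\int|f|^2,$$
where $\Lambda_n(c)$ is the best constant for the ball, namely Slepian's largest prolate eigenvalue [Sl].

The remaining results need no symmetry.

**Theorem C (Gaussian saturation).** *Let $V,W:\mathbb R^n\to\mathbb R\cup\{+\infty\}$ be Borel functions such that*
$$D(x,y):=V(x)+W(y)-\langle x,y\rangle\ge0\qquad\text{for all }x,y.$$
*For all integrable $F,G\ge0$ and all $0<r<1$,*
$$\iint e^{-\frac r{1-r^2}D(x,y)}\big(F(x)G(y)\big)^{\frac1{1+r}}dx\,dy\le(2\pi)^{\frac{nr}{1+r}}(1-r^2)^{\frac n2}\Big(\int F\int G\Big)^{\frac1{1+r}}. \tag{4}$$
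*Equality holds for $V=W=|\cdot|^2/2$ and $F=G=e^{-|\cdot|^2/2}$.*

With $F=f=e^{-V}$ and $G=g=e^{-W}$, the left side of (4) is exactly (1). Theorem C is thus a sharp upper bound for the Nakamura–Tsuji functional under the duality relation, at every $r$.

It also has a transport form. Write $h$ for differential entropy, $N(X)=e^{2h(X)/n}/(2\pi e)$ for entropy power, and $W_2$ for the Wasserstein distance.

**Corollary 2.** *Let $X\sim\mu$ and $Y\sim\nu$ be jointly distributed in $\mathbb R^n$, with finite second moments and finite joint entropy. Let $I=h(X)+h(Y)-h(X,Y)$. Then*
$$\mathbb E|X-Y|^2\ge W_2^2(\mu,\nu)+2n\sqrt{N(X)N(Y)}\,\Big(1-\sqrt{1-e^{-2I/n}}\Big).$$

Equality holds for standard Gaussian vectors with correlation $r\in[0,1)$. For independent $X,Y$ with $\mathbb EX=0$, the corollary and the bound $s\ge1+\log s$ give Fathi's symmetrized Talagrand inequality. That inequality is equivalent to the centered functional Blaschke–Santaló inequality [Ft].

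**Theorem D (Faifman's conjecture).** *For every convex body $K$ and every $0<a<1$,*
$$\mathcal V_K(a)\le\max\big\{v(K),\,v(K)^{\frac1{1+a}}\big\}\;\mathcal V_B(a). \tag{5}$$
*In particular, if the centroid of $K$ is the origin, then $\mathcal V_K(a)\le\mathcal V_B(a)$, with equality if and only if $K$ is an ellipsoid.*

### Method

We let the parameter in (1), or the exponent in $|\langle x,y\rangle|^p$, be complex. On the boundary of a suitable domain the kernel becomes a Fourier kernel, for which a sharp bound holds without any duality hypothesis. Duality serves only to control growth inside the domain, and the maximum principle then gives the inequality. In this way the analogy with Beckner's inequality noted in [NT1] becomes an implication.

The tools are classical: Stein's interpolation of analytic families [St], the spectrum of the cosine transform [Ru], Fejér's kernel, and Beckner's theorem [Be]. A different Fourier-analytic proof of $v(K)\le1$ was given by Bianchi and Kelly [BK]. The planar case of Theorem A needs a separate, elementary argument.

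## 2. A contractive analytic family

In Sections 2–5, $K$ is symmetric. Let $\mathbb S=S^{n-1}$ carry surface measure, and let $\rho_K$ be the radial function of $K$. We use the bilinear pairing $(f,g)=\int_{\mathbb S}fg$. Let $H_0$ and $H_1$ be the even and odd parts of complex $L^2(\mathbb S)$. For $\varepsilon\in\{0,1\}$ put $[t]^p_\varepsilon=|t|^p(\operatorname{sgn}t)^\varepsilon$.

Let $\Pi=\{\operatorname{Re}z>0\}$. The variables $z$ and $p$ are always related by
$$z=p+\frac n2.$$

For $p>-1$, the kernel $[\langle\theta,\eta\rangle]^p_\varepsilon$ defines a bounded operator on $H_\varepsilon$. By the Funk–Hecke theorem, it multiplies spherical harmonics of degree $k\equiv\varepsilon\pmod 2$ by a number $\lambda_k(p)$. These numbers are classical:
$$\lambda_\varepsilon(p)=2\pi^{\frac{n-1}2}\frac{\Gamma(\frac{p+1+\varepsilon}2)}{\Gamma(\frac{p+n+\varepsilon}2)},\qquad\lambda_{k+2}(p)=\frac{p-k}{p+k+n}\,\lambda_k(p). \tag{6}$$
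Indeed, for $p>k$, Rodrigues' formula and $k$ integrations by parts give
$$\lambda_k(p)=2\pi^{\frac{n-1}2}\,2^{-k}\,p(p-1)\cdots(p-k+1)\,\frac{\Gamma(\frac{p-k+1}2)}{\Gamma(\frac{p+k+n}2)},$$
and (6) follows for all $p>-1$ by analyticity.

For $z\in\overline\Pi$, let $C(z)$ be the operator on $H_\varepsilon$ that multiplies harmonics of degree $\varepsilon+2m$ by
$$\prod_{j=0}^{m-1}\frac{z-(\frac n2+\varepsilon+2j)}{z+(\frac n2+\varepsilon+2j)}.$$
Each factor has modulus at most $1$, so $\|C(z)\|\le1$. For every $g\in H_\varepsilon$, the map $z\mapsto C(z)g$ is continuous on $\overline\Pi$ and holomorphic on $\Pi$, because its expansion in harmonics converges uniformly. By (6),
$$\int_{\mathbb S}[\langle\theta,\eta\rangle]^p_\varepsilon\,g(\eta)\,d\eta=\lambda_\varepsilon(p)\,\big(C(z)g\big)(\theta),\qquad p>-1. \tag{7}$$

Define operators on $H_\varepsilon$ by
$$A_K(z)g=\rho_K^{\,z}\;C(z)\big(\rho_{K^\circ}^{\,z}\,g\big).$$

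**Lemma 3.** *For all $z\in\overline\Pi$, $\|A_K(z)\|\le1$.*

*Proof.* Fix unit vectors $f,g\in H_\varepsilon$ and put $h(z)=(f,A_K(z)g)$. This function is continuous on $\overline\Pi$ and holomorphic on $\Pi$. With $M=\max\rho_K\cdot\max\rho_{K^\circ}$ we have
$$|h(z)|\le M^{\operatorname{Re}z}.$$
So $h$ has exponential type, and $|h|\le1$ on the imaginary axis.

Put $u(\theta,\eta)=\rho_K(\theta)\rho_{K^\circ}(\eta)\langle\theta,\eta\rangle$. Polarity and symmetry give $|u|\le1$. For real $p>0$, formula (7) gives
$$h(z)=\frac1{\lambda_\varepsilon(p)}\iint[u(\theta,\eta)]^p_\varepsilon\,\big(\rho_K(\theta)\rho_{K^\circ}(\eta)\big)^{n/2}f(\theta)g(\eta)\,d\theta\,d\eta.$$
The integral is bounded uniformly in $p$, and $1/\lambda_\varepsilon(p)=O(p^{(n-1)/2})$ by Stirling's formula. Hence $h$ grows at most polynomially on the positive real axis.

Let $\delta>0$. The function $e^{-\delta z}h(z)$ has exponential type and is bounded on the imaginary axis and on the positive real axis. The Phragmén–Lindelöf theorem, applied in each of the two quadrants, shows that it is bounded on $\Pi$. It is therefore bounded by its supremum on the imaginary axis, which is at most $1$. Let $\delta\to0$. ∎

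Write $I_p(K)=\int_K\int_{K^\circ}|\langle x,y\rangle|^p\,dy\,dx$, and define
$$R(z)=\frac1{n|B|}\big(\rho_K^{n/2},\,A_K(z)\rho_{K^\circ}^{n/2}\big).$$
This function is continuous on $\overline\Pi$ and holomorphic on $\Pi$. Since $\|\rho_K^{n/2}\|^2=n|K|$, Lemma 3 gives
$$|R(z)|\le\sqrt{v(K)},\qquad z\in\overline\Pi. \tag{8}$$

In polar coordinates,
$$I_p(K)=\frac1{(p+n)^2}\iint\rho_K(\theta)^{p+n}\rho_{K^\circ}(\eta)^{p+n}|\langle\theta,\eta\rangle|^p\,d\theta\,d\eta.$$
By (7), for every $p>-1$,
$$I_p(K)=R(z)\,I_p(B),\qquad I_p(B)=\frac{n|B|\,\lambda_0(p)}{(p+n)^2}. \tag{9}$$
Together, (8) and (9) already prove (2) for $\phi(t)=|t|^p$, $p>-1$. In particular $v(K)\le1$ and $I_p(K)\le I_p(B)$.

## 3. Proof of Theorem A for $n\ge3$

Inequalities between real moments do not imply an inequality between densities. We use the complex bound (8), through the following lemma.

**Lemma 4.** *Let $R$ be continuous on $\overline\Pi$ and holomorphic on $\Pi$, with $|R|\le c$. Then there is a continuous function $b$ on $[0,\infty)$ such that $|b(s)|\le cs$ and*
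$$\frac{R(z)}{z^2}=\int_0^\infty e^{-zs}b(s)\,ds,\qquad z\in\Pi.$$

*Proof.* For $s\in\mathbb R$ and $\sigma>0$, put
$$b(s)=\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma}R(z)\frac{e^{sz}}{z^2}\,dz.$$
By Cauchy's theorem this does not depend on $\sigma$. For $s\le0$ we have $|b(s)|\le c/(2\sigma)$ for every $\sigma$, so $b(s)=0$.

For $s>0$ it follows that $b(s)=b(s)-2b(0)+b(-s)$. The function $(e^{sz}-2+e^{-sz})/z^2$ is entire and is $O(|z|^{-2})$ in vertical strips. We may therefore move the line of integration to the imaginary axis:
$$b(s)=\frac1\pi\int_{\mathbb R}R(i\tau)\,\frac{1-\cos s\tau}{\tau^2}\,d\tau.$$
This Fejér kernel is nonnegative and has total mass $s$. Thus $|b(s)|\le cs$. Fourier inversion, applied to the integrable function $e^{-\sigma s}b(s)$, gives the stated Laplace transform. ∎

**Lemma 5.** *If $n\ge3$, there is a nonnegative measure $\mu$ on $[0,\infty)$ such that, for all large real $z$,*
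$$z^2I_p(B)=\int e^{-zs}\,d\mu(s).$$

*Proof.* Let $\mathcal P$ be the class of functions that, for large real $p$, are Laplace transforms of nonnegative measures on $[0,\infty)$. This class is closed under products and under translations of the variable. It contains $1/(p+a)$ for every real $a$. By the beta integral, it contains $\Gamma(\frac{p+a}2)/\Gamma(\frac{p+a'}2)$ whenever $a'\ge a$.

By (6) and (9), $z^2I_p(B)$ is a positive multiple of
$$\frac{(p+\frac n2)^2}{(p+1)(p+3)(p+n)}\cdot\frac{\Gamma(\frac{p+5}2)}{\Gamma(\frac{p+n+2}2)}.$$
The second factor lies in $\mathcal P$ because $n\ge3$. It remains to treat the first.

For $n\ge4$, write
$$\frac{(p+\frac n2)^2}{(p+1)(p+3)}=1+\frac{(n-2)^2}{8(p+1)}-\frac{(n-6)^2}{8(p+3)}.$$
This lies in $\mathcal P$, since $(n-2)^2e^{-s}\ge(n-6)^2e^{-3s}$ for $s\ge0$. So does its product with $1/(p+n)$.

For $n=3$,
$$\frac{(p+\frac32)^2}{(p+1)(p+3)^2}=\frac1{16}\int_0^\infty e^{-(p+3)s}\big(e^{2s}+15-18s\big)\,ds.$$
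The bracket has minimum $24-18\log3>0$. ∎

*Proof of Theorem A for $n\ge3$.* Put $w_K(s)=2e^{(n/2-1)s}m_K(e^{-s})$ for $s\ge0$. The substitution $t=e^{-s}$ gives
$$\int_0^\infty e^{-zs}w_K(s)\,ds=2\int_0^1t^pm_K(t)\,dt=I_p(K).$$
By (9) and Lemma 5, for large real $z$,
$$I_p(B)=\frac1{z^2}\int e^{-zs}d\mu(s),\qquad I_p(K)=\frac{R(z)}{z^2}\int e^{-zs}d\mu(s).$$
Apply Lemma 4 with $c=\sqrt{v(K)}$. By uniqueness of the Laplace transform, for almost every $s>0$,
$$w_B(s)=\int_{[0,s]}(s-\sigma)\,d\mu(\sigma),\qquad w_K(s)=\int_{[0,s]}b(s-\sigma)\,d\mu(\sigma).$$
Since $\mu\ge0$ and $|b(s-\sigma)|\le\sqrt{v(K)}\,(s-\sigma)$, we obtain $w_K\le\sqrt{v(K)}\,w_B$ almost everywhere. The densities $m_K$ and $m_B$ are even and continuous, so (3) follows, and with it (2). ∎

## 4. Proof of Theorem A in the plane

It suffices to prove (2) for continuous $\phi\ge0$. By approximation we may then assume that $\partial K$ is smooth with positive curvature. The same then holds for $\partial K^\circ$.

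Let $J$ be the rotation by $\pi/2$, so that $\det(a,b)=\langle Ja,b\rangle$. Parametrize $\partial K$ by $x(\alpha)$ and $\partial K^\circ$ by $y(\beta)$ so that
$$\det(x,x')=\det(y,y')=1.$$
The parameters $\alpha$ and $\beta$ run over circles of lengths $2|K|$ and $2|K^\circ|$.

The vector $-Jx'$ is normal to $\partial K$ at $x$, and $\langle x,-Jx'\rangle=1$. Hence $x'$ runs once counterclockwise around $J\partial K^\circ$. Likewise $y'\in J\partial K$, and so $|\langle x',y'\rangle|\le1$. Differentiating $\det(x,x')=1$ gives $x''=-\kappa x$, where $\kappa=\det(x',x'')$. The area formula for the curve $x'$ gives
$$\int\kappa\,d\alpha=2|K^\circ|.$$

Put $u(\alpha,\beta)=\langle x(\alpha),y(\beta)\rangle$. By these facts and the multiplicativity of the determinant,
$$u_{\alpha\alpha}=-\kappa u,\qquad|u_{\alpha\beta}|\le1,\qquad u\,u_{\alpha\beta}-u_\alpha u_\beta=1. \tag{10}$$

Fix $t\in(-1,1)$. For each $\alpha$, the line $\{y:\langle x(\alpha),y\rangle=t\}$ crosses $\partial K^\circ$ transversally at two points $y(\beta_\pm(\alpha))$, distinguished by the sign of $u_\beta$. The maps $\beta_\pm$ are smooth. Along either graph,
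$$u_\alpha+u_\beta\beta_\pm'=0,\qquad-u_\alpha u_\beta=1-t\,u_{\alpha\beta}>0.$$
Therefore
$$\beta_\pm'>0,\qquad u_\alpha^2=(1-t\,u_{\alpha\beta})\,\beta_\pm'.$$
For each $\beta$ there are exactly two values of $\alpha$ with $u(\alpha,\beta)=t$. So both covering maps $\beta_\pm$ have degree one, and $\int\beta_\pm'\,d\alpha=2|K^\circ|$.

The derivative of $\alpha\mapsto u_\alpha(\alpha,\beta_\pm(\alpha))$ integrates to zero. By (10),
$$\int u_{\alpha\beta}\,\beta_\pm'\,d\alpha=-\int u_{\alpha\alpha}\,d\alpha=t\int\kappa\,d\alpha=2t|K^\circ|.$$
We obtain the exact identity
$$\int u_\alpha(\alpha,\beta_\pm(\alpha))^2\,d\alpha=2|K^\circ|\,(1-t^2). \tag{11}$$

The chord $y(\beta_+)-y(\beta_-)$ is orthogonal to $x$, so it equals $c(\alpha,t)Jx$ for a scalar $c(\alpha,t)$. Pairing with $x'$ shows that
$$c(\alpha,t)=u_\alpha(\alpha,\beta_+)-u_\alpha(\alpha,\beta_-).$$
By (11) and the Cauchy–Schwarz inequality,
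$$\int|c(\alpha,t)|\,d\alpha\le4\sqrt{|K||K^\circ|}\,\sqrt{1-t^2}. \tag{12}$$
For the disc, (12) is an equality.

Finally, write points of $K$ as $s\,x(\alpha)$, with area element $s\,ds\,d\alpha$. Since $|c|$ is the chord length divided by $|x|$, Fubini's theorem gives
$$\int_K\int_{K^\circ}\phi(\langle x,y\rangle)\,dy\,dx=\int_0^1\int_{-1}^1s\,\phi(st)\Big(\int|c(\alpha,t)|\,d\alpha\Big)\,dt\,ds.$$
Inserting (12) proves (2). ∎

## 5. Proofs of Theorem B and Corollary 1

We normalize the Hardy spaces $H^q(\Pi)$ by
$$\|h\|_{H^q}^q=\sup_{\sigma>0}\frac1{2\pi}\int_{\mathbb R}|h(\sigma+i\tau)|^q\,d\tau.$$
We use two standard facts [Du]. The Laplace transform is an isometry of $L^2(0,\infty)$ onto $H^2$ (Paley–Wiener). Every $h\in H^1$ factors as $h=h_1h_2$ with $\|h_1\|_{H^2}\|h_2\|_{H^2}=\|h\|_{H^1}$ (Riesz).

*Proof of Theorem B.* The operator $T^K_\phi$ preserves parity. It therefore suffices to show that
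$$\Big|\int_K\int_{K^\circ}\phi(\langle x,y\rangle)f(x)g(y)\,dy\,dx\Big|\le\|T^B_\phi\|\,\|f\|_2\|g\|_2 \tag{13}$$
for $f\in L^2(K)$ and $g\in L^2(K^\circ)$ of the same parity $\varepsilon$.

For $z\in\Pi$, define an element $\mathcal M_Kf(z)$ of $H_\varepsilon$ by
$$\mathcal M_Kf(z)(\theta)=\rho_K(\theta)^{-z}\int_0^{\rho_K(\theta)}f(r\theta)\,r^{z+n/2-1}\,dr.$$
With $r=\rho_K(\theta)e^{-s}$, this is the Laplace transform in $s$ of $r^{n/2}f(r\theta)$. That function has norm $\|f\|_2$ in $L^2(ds\,d\theta)$. Hence $\mathcal M_Kf$ is holomorphic, and by Plancherel's theorem
$$\frac1{2\pi}\int_{\mathbb R}\|\mathcal M_Kf(\sigma+i\tau)\|^2\,d\tau\le\|f\|_2^2,\qquad\sigma>0.$$

Put
$$h(z)=\big(\mathcal M_Kf(z),\,A_K(z)\,\mathcal M_{K^\circ}g(z)\big).$$
By Lemma 3 and the Cauchy–Schwarz inequality, $\|h\|_{H^1}\le\|f\|_2\|g\|_2$. Polar coordinates and (7) give
$$\int_K\int_{K^\circ}[\langle x,y\rangle]^p_\varepsilon\,f(x)g(y)\,dy\,dx=\lambda_\varepsilon(p)\,h(z),\qquad p\ge0. \tag{14}$$

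Factor $h=h_1h_2$ as above, and let $h_j$ be the Laplace transform of $F_j\in L^2(0,\infty)$. Choose a real spherical harmonic $Y$ of degree $\varepsilon$ with $\|Y\|=1$. Define functions on $B$ by
$$f_j(r\theta)=r^{-n/2}F_j(-\log r)\,Y(\theta),\qquad j=1,2.$$
Then $\|f_1\|_2\|f_2\|_2\le\|f\|_2\|g\|_2$ and $\mathcal M_Bf_j=h_jY$. Also $A_B(z)Y=C(z)Y=Y$. So the identity (14) for the triple $(B,f_1,f_2)$ has the same right side as for $(K,f,g)$.

Consider the images under $\langle x,y\rangle$ of the measures $f(x)g(y)\,dx\,dy$ on $K\times K^\circ$ and $f_1(x)f_2(y)\,dx\,dy$ on $B\times B$. Both are finite complex measures on $[-1,1]$. Their moments of parity $\varepsilon$ agree by (14), and their other moments vanish. Hence they are equal. The left side of (13) therefore equals $|\int_Bf_2\,T^B_\phi f_1|$, and (13) follows. ∎

*Proof of Corollary 1.* We use Ball's passage from functions to bodies, as in [Ba, FM, HL]. By monotone convergence, assume that $f$ and $g$ are bounded and have bounded support. Put $q=n+p$ and define
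$$\alpha(\theta)^q=q\int_0^\infty s^{q-1}f(s\theta)\,ds,\qquad\beta(\eta)^q=q\int_0^\infty s^{q-1}g(s\eta)\,ds,$$
$$c^q=q\int_0^\infty s^{q-1}\psi(s^2)\,ds.$$
We may assume $c<\infty$.

The multiplicative Prékopa–Leindler inequality says that, for nonnegative functions on $(0,\infty)$, the condition $k_1(s)k_2(t)\le k(\sqrt{st})^2$ implies $\int k_1\int k_2\le(\int k)^2$. For $\langle\theta,\eta\rangle>0$, apply it to
$$k_1(s)=s^{q-1}f(s\theta),\qquad k_2(s)=s^{q-1}g(s\eta),\qquad k(s)=s^{q-1}\psi(\langle\theta,\eta\rangle s^2).$$
Together with evenness, this gives $\alpha(\theta)\beta(\eta)|\langle\theta,\eta\rangle|\le c^2$ for all $\theta,\eta$.

If $c=0$, both sides of the corollary vanish. Otherwise let $E$ and $E'$ be the symmetric star sets with radial functions $\alpha/c$ and $\beta/c$. The left side of the corollary equals $c^{2q}\int_E\int_{E'}|\langle x,y\rangle|^p$, and the right side equals $c^{2q}I_p(B)$. We may assume $|E|>0$. Then $K=\overline{\operatorname{conv}}\,E$ is a symmetric convex body and $E'\subset K^\circ$. The claim follows from $I_p(K)\le I_p(B)$. ∎

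## 6. Proofs of Theorem C and Corollary 2

Beckner's sharp Hausdorff–Young inequality [Be], in bilinear form, states that for $1<q\le2$, $q'=q/(q-1)$ and real $\tau\ne0$,
$$\Big|\iint e^{i\tau\langle x,y\rangle}f(x)g(y)\,dx\,dy\Big|\le\Big(\frac{2\pi}{|\tau|}\Big)^{n/q'}\Big(\frac{q^{1/q}}{(q')^{1/q'}}\Big)^{n/2}\|f\|_q\|g\|_q. \tag{15}$$
For $q=2$ this is Plancherel's theorem.

*Proof of Theorem C.* Points where $V$ or $W$ is infinite contribute nothing to the left side of (4). By monotone convergence, we may assume that $F$ vanishes outside a set $E$ of finite measure on which $V$ is finite and $F$ is bounded above and below by positive constants. Assume the same for $G$ and $W$, with a set $E'$. By homogeneity, assume $\int F=\int G=1$.

Let $\Omega=\{w\in\mathbb C:|w|<1,\ \operatorname{Re}w>0\}$. For $w\in\overline\Omega\setminus\{1\}$, define
$$\Psi(w)=\int_E\int_{E'}e^{-\frac w{1-w^2}D(x,y)}\big(F(x)G(y)\big)^{\frac1{1+w}}\,dy\,dx,$$
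$$\Psi_0(w)=(2\pi)^{\frac{nw}{1+w}}(1-w^2)^{n/2},$$
using the principal branch. On this set $|1+w|\ge1$ and
$$\operatorname{Re}\frac w{1-w^2}=\frac{(1-|w|^2)\operatorname{Re}w}{|1-w^2|^2}\ge0. \tag{16}$$
Since $D\ge0$, the integrand is uniformly bounded. So $\Psi$ is bounded and continuous on $\overline\Omega\setminus\{1\}$, and holomorphic on $\Omega$.

We claim that $|\Psi|\le|\Psi_0|$ on $\partial\Omega\setminus\{1\}$. At $w=0$ both functions equal $1$. At any other such point, (16) shows that $w/(1-w^2)=i\tau$ for a real $\tau\ne0$. Define $q$ by $1/q=\operatorname{Re}\frac1{1+w}$. Then $\Psi(w)$ is the integral in (15) for
$$f=\mathbf 1_E\,e^{-i\tau V}F^{\frac1{1+w}},\qquad g=\mathbf 1_{E'}\,e^{-i\tau W}G^{\frac1{1+w}},$$
and $\|f\|_q=\|g\|_q=1$. There are two cases.

* If $|w|=1$, then $q=2$ and $|\tau|^{-1}=|1-w^2|$. So (15) gives
$$|\Psi(w)|\le(2\pi)^{n/2}|1-w^2|^{n/2}=|\Psi_0(w)|.$$

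* If $w=ib$ with $0<|b|<1$, then $q=1+b^2$, $q'=q/b^2$ and $\tau=b/q$. Thus $\tau^{-2}=qq'$, and (15) gives
$$|\Psi(w)|\le(2\pi)^{n/q'}(qq')^{\frac n{2q'}}\,q^{\frac n{2q}}\,(q')^{-\frac n{2q'}}=(2\pi)^{n/q'}q^{n/2}=|\Psi_0(w)|.$$

This proves the claim.

Near $w=1$ we have $|\Psi/\Psi_0|=O(|1-w|^{-n/2})$. Also $\operatorname{Re}(1-w)^{-1/2}\ge(2|1-w|)^{-1/2}$ on $\overline\Omega\setminus\{1\}$. Hence, for $\delta>0$, the function
$$e^{-\delta(1-w)^{-1/2}}\,\Psi(w)/\Psi_0(w)$$
extends continuously to $\overline\Omega$, with value $0$ at $w=1$. Its modulus is at most $1$ on $\partial\Omega$, and therefore on $\Omega$. Letting $\delta\to0$ and taking $w=r$ proves (4).

For the Gaussian data in the statement, the left side of (4) is
$$\iint\exp\Big(-\frac{|x|^2+|y|^2-2r\langle x,y\rangle}{2(1-r^2)}\Big)\,dx\,dy=(2\pi)^n(1-r^2)^{n/2},$$
which equals the right side. ∎

*Proof of Corollary 2.* The inequality is homogeneous under $(X,Y)\mapsto(cX,cY)$. So we may assume $N(X)N(Y)=1$, that is, $h(X)+h(Y)=n\log(2\pi e)$.

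By Kantorovich duality, there are $V,W$ as in Theorem C with
$$\Delta:=\mathbb E\,D(X,Y)=\tfrac12\big(\mathbb E|X-Y|^2-W_2^2(\mu,\nu)\big).$$
Let $F$ and $G$ be the densities of $X$ and $Y$. By Jensen's inequality with respect to the law of $(X,Y)$, the logarithm of the left side of (4) is at least
$$h(X,Y)-\frac r{1-r^2}\,\Delta-\frac{h(X)+h(Y)}{1+r}.$$
Thus (4) gives, for every $0<r<1$,
$$\frac r{1-r^2}\,\Delta\ge\frac{nr}{1+r}-I-\frac n2\log(1-r^2).$$
If $1-r^2\le e^{-2I/n}$, it follows that $\Delta\ge n(1-r)$. Let $r$ decrease to $\sqrt{1-e^{-2I/n}}$. ∎

## 7. Proof of Theorem D

Now $K$ is any convex body with the origin in its interior, and $\|\cdot\|_K$ is its gauge. For $0<r<1$, put
$$\Phi_K(r)=\iint\exp\Big(-\tfrac12\|x\|_K^2-\tfrac12\|y\|_{K^\circ}^2+r\langle x,y\rangle\Big)\,dx\,dy.$$
In particular $\Phi_B(r)=(2\pi)^n(1-r^2)^{-n/2}$.

Apply Theorem C with $V=\frac12\|\cdot\|_K^2$, $W=\frac12\|\cdot\|_{K^\circ}^2$, $F=e^{-V}$ and $G=e^{-W}$. Then $\int F\int G=(2\pi)^nv(K)$. By homogeneity, the left side of (4) equals $(1-r^2)^n\Phi_K(r)$. Hence
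$$\Phi_K(r)\le v(K)^{\frac1{1+r}}\,\Phi_B(r). \tag{17}$$

It remains to express the Funk volume as a positive combination of the numbers $\Phi_K(r)$.

**Lemma 6.** *For $0<a<1$,*
$$\mathcal V_K(a)=\frac2{\pi\,n!}\int_0^a\frac{r^n\,\Phi_K(r)}{\sqrt{a^2-r^2}}\,dr.$$

*Proof.* On $\mathbb S\times\mathbb S$, put
$$d\nu=\rho_K(\theta)^n\rho_{K^\circ}(\eta)^n\,d\theta\,d\eta,\qquad u=\rho_K(\theta)\rho_{K^\circ}(\eta)\langle\theta,\eta\rangle\le1.$$
For $0<s<1$, let
$$L(s)=\int\frac{s^{n-1}}{(1-su)^n}\,d\nu.$$
All integrands below are nonnegative, so we may freely change the order of integration.

The support function of $K$ is $1/\rho_{K^\circ}$. Therefore
$$|(K-x)^\circ|=\frac1n\int_{\mathbb S}\big(\rho_{K^\circ}(\eta)^{-1}-\langle x,\eta\rangle\big)^{-n}d\eta.$$
Writing $x=s\rho_K(\theta)\theta$ and integrating over $aK$, we get
$$\mathcal V_K(a)=\frac1n\int_0^aL(s)\,ds. \tag{18}$$

In the same coordinates,
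$$\Phi_K(r)=\int\!\!\int_0^\infty\!\!\int_0^\infty e^{-(s^2+t^2)/2+rstu}(st)^{n-1}\,ds\,dt\,d\nu.$$
Substitute $s=\sqrt\sigma\,e^{\xi/2}$ and $t=\sqrt\sigma\,e^{-\xi/2}$, so that $ds\,dt=\frac12\,d\sigma\,d\xi$. Integrating in $\sigma$ gives
$$\Phi_K(r)=(n-1)!\int\!\!\int_0^\infty\frac{d\xi}{(\cosh\xi-ru)^n}\,d\nu.$$
Now put $s=r/\cosh\xi$, so that $|d\xi|=r\,ds/(s\sqrt{r^2-s^2})$. Then
$$r^n\Phi_K(r)=(n-1)!\int_0^r\frac{r\,L(s)}{\sqrt{r^2-s^2}}\,ds.$$
Multiply by $(a^2-r^2)^{-1/2}$ and integrate over $0<r<a$. Since
$$\int_s^a\frac{r\,dr}{\sqrt{(a^2-r^2)(r^2-s^2)}}=\frac\pi2,$$
the result is $\frac\pi2(n-1)!\int_0^aL(s)\,ds$. Comparing with (18) proves the lemma. ∎

For $0<r<a$ we have $v(K)^{1/(1+r)}\le\max\{v(K),v(K)^{1/(1+a)}\}$. So (17) and Lemma 6, applied to $K$ and to $B$, give (5).

If the centroid of $K$ is the origin, then $v(K)\le1$, and hence $\mathcal V_K(a)\le\mathcal V_B(a)$. Equality forces $v(K)=1$, so $K$ is an ellipsoid. Conversely, centered ellipsoids give equality because $\mathcal V_K(a)$ is invariant under invertible linear maps. This proves Theorem D. ∎
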